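\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\we}{\wedge}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vi}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\si}{\sigma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\orb}{\mathrm{orb}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Collapsing $G_2$-manifolds from branched maximal sections}
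\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donaldson proposed that a $G_2$-manifold fibred by very small K3 surfaces, with nodal fibres over a link, is described by a \emph{branched maximal section} over a 3-manifold $B$. He conjectured that every such section which avoids excess $-2$ classes gives rise to torsion-free $G_2$-structures. We construct these structures. From the section we build a compact 7-manifold $M\to B$, gluing in Li's Calabi--Yau metric on $\C^3$ along the circles of nodes, and obtain a 1-parameter family of torsion-free $G_2$-structures on $M$ which collapses to $B$. The holonomy is $G_2$ exactly when $\pi_1(B)$ is finite. The main tool extends Chan's circle-invariant form of Joyce's existence theorem to structures with no symmetry. We obtain coassociative K3 fibres over any compact set disjoint from the link, but do not construct the singular coassociative fibres.
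\end{abstract}

\maketitle

\section{Introduction}

A \emph{$G_2$-manifold} is a 7-manifold with a positive 3-form $\vi$ such that $\vi$ and its Hodge dual are closed. A 4-dimensional submanifold on which $\vi$ vanishes is \emph{coassociative}. Donaldson \cite{D1} studied $G_2$-manifolds with a \emph{Kovalev--Lefschetz fibration} $\pi:M\to B$, whose fibres are coassociative K3 surfaces that acquire a node over a link $L\subset B$. When the diameter $\ep$ of the fibres tends to zero, the equations formally reduce to the maximal submanifold equation for a section $h$ of a flat bundle with fibre $H^2(K3,\R)$, branched along $L$. He conjectured \cite[\S3.1]{D1} that this reduction can be reversed: a maximal section which avoids excess $-2$ classes should produce torsion-free $G_2$-structures for all small $\ep$.

Two cases of this problem have been treated before. Donaldson found formal power series solutions over a ball with no singular fibres \cite{D1}. Li \cite{L2} described the collapsing Ricci-flat metrics on a Calabi--Yau 3-fold with a Lefschetz K3 fibration, which corresponds to $B=S^1\times S^2$. He used the complex Monge--Amp\`ere equation, and modelled the nodes on a complete Calabi--Yau metric on $\C^3$ \cite{L1}, also found in \cite{CR,Sz}. Fibrations of twisted connected sums \cite{K,E} start from a $G_2$-manifold which is already known. The goal of this paper is to construct the torsion-free $G_2$-structures from $h$ alone, for every compact $B$ and every $L$. The result is Theorem \ref{main}. It needs no symmetry, and no hypothesis on the linearization of the maximal submanifold equation.

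Our starting point is an idea of Chan \cite[\S3.3]{Ch}. Joyce's existence theorem \cite[Thm.~11.6.1]{J} applies when the torsion has $L^2$-norm much less than $t^{7/2}$, where $t$ is the smallest length scale. Chan observed that for circle-invariant structures the estimates are six-dimensional, so that $t^3$ may replace $t^{7/2}$. In our problem $t=\ep^{4/3}$, and the natural approximate solution has torsion of $L^2$-norm about $\ep^4=t^3$. This is far too large for Joyce's theorem, and it lies just at the threshold of Chan's.

We add two things to Chan's argument. First, the circle symmetry can be replaced by a bound on one Lie derivative, along a vector field supported near the singular fibres. Second, Widman's hole-filling method \cite{W} shows that the correction term cannot concentrate at the nodes. This gains a small power of $\ep$, which is enough to cross the threshold. No linearized operator has to be inverted on the collapsing manifold.

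Donaldson's conjecture also asks that all the fibres be coassociative for the torsion-free form, and we prove less than this. All fibres of our $\pi$ are coassociative for a closed positive form $\vi_\ep$, and the torsion-free form differs from $\vi_\ep$ by an exact form of size $O(\ep^\kappa)$. We deform the fibres to coassociatives of the torsion-free form only over compact subsets of $B\setminus L$. Section 5.5 compares the theorem with the conjecture in detail.

Section 2 collects background material. The existence theorem is proved in \S3. In \S4 we define branched maximal sections and study the model on $\C^3$. Section 5 constructs $M$ and the approximate solutions, and proves the main result.

\section{Background material}

Our reference for this section is \cite{J}. On $\R^7=\R^3\oplus\R^4$ put
\begin{equation}\label{triple}
\om_1=dx_{45}+dx_{67},\qquad \om_2=dx_{46}-dx_{57},\qquad \om_3=-dx_{47}-dx_{56}.
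\end{equation}
A 3-form $\vi$ is \emph{positive} if at each point it is equivalent to $dx_{123}+\sum dx_i\we\om_i$. It determines a metric $g$ and a 4-form $\Theta(\vi)=*\vi$, which in this model is $dx_{4567}+\sum dx_{jk}\we\om_i$, with $(i,j,k)$ cyclic. The form $\vi$ is \emph{torsion-free} if $d\vi=d\Theta(\vi)=0$. If $(\om,\Om)$ is an SU(3)-structure, normalized by $\om^3=\frac{3i}{4}\Om\we\bar\Om$, then
\begin{equation}\label{product}
\Theta(ds\we\om+\Re\Om)=\tfrac12\om^2-ds\we\Im\Om .
\end{equation}

\begin{prop}[{Joyce \cite[Prop.~10.3.5, Thm.~10.3.7]{J}}]\label{joyce}
There are a universal constant $\ep_0>0$ and a smooth, natural, pointwise map $(\vi,\chi)\mapsto Q_\vi(\chi)$ into 3-forms, vanishing to second order at $\chi=0$, with the following property. Let $\vi$ be a closed positive 3-form on a compact 7-manifold, let $d^*\psi=d^*\vi$, and let $\chi$ be an exact 3-form, with $\|\psi\|_{C^0},\|\chi\|_{C^0}\le\ep_0$. If
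\begin{equation}\label{jeq}
d^*\chi=d^*\big(\psi+\tfrac13\langle\chi,\vi\rangle\psi+Q_\vi(\chi)\big),
\end{equation}
then $\vi+\chi$ is torsion-free.
\end{prop}

A \emph{hyperk\"ahler triple} on a 4-manifold is a triple of closed 2-forms which is pointwise equivalent to \eqref{triple}. Thus $\om_i\we\om_j=2\delta_{ij}\mu$, where $\mu$ is the volume form. Let $\Lambda$ be the K3 lattice. A \emph{root}, or $-2$ class, is an element $\delta\in\Lambda$ with $\delta\cdot\delta=-2$.

\begin{thm}[{Torelli theorem; see \cite[\S7.3]{J}, \cite{KT}}]\label{torelli}
Let $v_1,v_2,v_3\in\Lambda\otimes\R$ satisfy $v_i\cdot v_j=2\delta_{ij}$.
\begin{enumerate}
\item[(i)] If no root is orthogonal to all the $v_i$, there is a marked K3 surface with a hyperk\"ahler triple in the classes $v_i$. It is unique up to a unique isomorphism.
\item[(ii)] If the only such roots are $\pm\delta$, the same holds with a hyperk\"ahler orbifold having one singular point $\C^2/\{\pm1\}$. The marking is that of its minimal resolution, taken up to reflection in $\delta$.
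\end{enumerate}
In each case smooth families of triples $(v_i)$ give smooth families of such spaces.
\end{thm}

On a hyperk\"ahler K3 surface let $G$ be the inverse of the Laplacian on functions of mean zero. It acts on self-dual forms $\sum f_i\om_i$ through their coefficients. On these forms $(dd^*)^+=(d^*d)^+=\frac12\Delta$. Also, an exact anti-self-dual form is zero, and an exact 3-form has a self-dual primitive. So an exact form $a$ of degree 1, 2 or 3 has the primitive
\begin{equation}\label{prim}
G\,d^*a,\qquad 2\,d^*G\,a^+,\qquad\text{or}\qquad 2\,G\,(d^*a)^+
\end{equation}
respectively.

\section{Nearly torsion-free $G_2$-structures}

In \S3.1 we prove an existence theorem in a weighted norm which involves one Lie derivative. In \S3.2 we show how to find suitable weights. Throughout, $P$ is the $L^2$-orthogonal projection of 3-forms onto the closure of the exact ones.

\subsection{An existence result}

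\begin{definition}
A \emph{closed pair} $(\vi,\vt)$ on a compact 7-manifold $M$ consists of a closed positive 3-form and a closed 4-form. Its \emph{torsion} is $\psi=\vi-*\vt$. Thus $d^*\psi=d^*\vi$ and $*\psi=\Theta(\vi)-\vt$.

Suppose we are also given positive functions $r,W$, a vector field $\xi$ and a constant $D$. Let $B_x$ be the ball of radius $r(x)/D$ about $x$. For a 3-form $\chi$ put
\begin{align*}
\|\chi\|_W&=\|W\chi\|_{L^2}+\|W\Lie_\xi\chi\|_{L^2},\\
\|\chi\|_*&=\|\chi\|_W+\|\chi\|_{C^0}+\sup_x r(x)^{1/2}[\chi]_{C^{0,1/2}(\frac12B_x)}.
\end{align*}
\end{definition}

\begin{thm}\label{exist}
Given $D>0$ there are $c,K>0$ with the following property. Let $(\vi,\vt)$ be a closed pair, and suppose that for all $x\in M$ and all smooth 3-forms $\chi$:
\begin{enumerate}
\item[(i)] the injectivity radius at $x$ is at least $r(x)/D$, the function $r$ varies on $B_x$ by a factor at most $D$, and $r^k|\nabla^k\vi|+r^{k+2}|\nabla^k\mathrm{Rm}|\le D$ for $k\le2$;
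\item[(ii)] $|\Lie_\xi\vi|\le D$;
\item[(iii)] $\|WP\chi\|_{L^2}\le D\|W\chi\|_{L^2}$;
\item[(iv)] $r(x)^{-7/2}\|\chi\|_{L^2(B_x)}\le D\|\chi\|_W$.
\end{enumerate}
If $\|\psi\|_*\le c$, there is a smooth exact $\chi$ with $\|\chi\|_*\le K\|\psi\|_*$ such that $\vi+\chi$ is torsion-free.
\end{thm}

The situation of \cite[Thm.~3.9]{Ch} corresponds to $r=t$, $W=t^{-3}$ and $\Lie_\xi\vi=0$.

\begin{proof}
All constants depend only on $D$. We first show that $P$ is bounded for $\|\cdot\|_*$. Let $F$ be smooth and $\chi=PF$, so that $d*(\chi-F)=0$. The Lie derivative of the Hodge star is $*A$, for an endomorphism $A$ which is bounded by (ii). Hence
\[
d*\big(\Lie_\xi(\chi-F)+A(\chi-F)\big)=0 .
\]
As $\Lie_\xi\chi$ is exact, this says that $\Lie_\xi\chi=P(\Lie_\xi F-A(\chi-F))$. Two uses of (iii) give $\|\chi\|_W\le C\|F\|_W$.

Next, $d\chi=0$ and $d^*\chi=d^*F$. By (i), the Schauder estimate for this system holds uniformly on the balls $B_x$ after rescaling. It bounds the scaled H\"older norm of $\chi$ on $\frac12B_x$ by a multiple of $\|F\|_*+r(x)^{-7/2}\|\chi\|_{L^2(B_x)}$. With (iv) we obtain $\|PF\|_*\le C\|F\|_*$.

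Write $\mathcal F(\chi)$ for the bracket in \eqref{jeq}. By naturality,
\[
\Lie_\xi Q_\vi(\chi)=\partial_\vi Q\,(\Lie_\xi\vi)+\partial_\chi Q\,(\Lie_\xi\chi),
\]
and the term containing $\psi$ has a similar derivative. Each resulting product contains at most one factor $\Lie_\xi\chi$ or $\Lie_\xi\psi$. We estimate that factor in the weighted $L^2$-norm and the others in $C^0$. For small $\chi,\chi'$ this gives
\[
\|\mathcal F(\chi)-\mathcal F(\chi')\|_*\le C\big(\|\psi\|_*+\|\chi\|_*+\|\chi'\|_*\big)\|\chi-\chi'\|_* .
\]
If $c$ is small, the sequence $\chi_0=0$, $\chi_{j+1}=P\mathcal F(\chi_j)$ therefore converges, and its limit has $\|\chi\|_*\le K\|\psi\|_*$. The limit is a closed, H\"older continuous weak solution of \eqref{jeq}. This system is a small perturbation of $d+d^*$, so $\chi$ is smooth by elliptic regularity. It is exact, and Proposition \ref{joyce} applies.
\end{proof}

\subsection{Weights from hole-filling}

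\begin{prop}\label{hole}
Given $D>8$ there are $\gamma\in(0,\frac12]$ and $C$ with the following property. Let $\rho:M\to[t,\infty)$ be measurable and $\rho_1\ge Dt$. Suppose that for each $a\in[Dt,\rho_1]$ and each smooth exact 3-form $\chi$ there is $\chi'$ in the $L^2$-closure of the exact forms, such that
\[
\chi'=\chi\ \text{ on }\{\rho<a/8\},\qquad \chi'=0\ \text{ on }\{\rho\ge a\},\qquad \|\chi'\|_{L^2(Z)}\le D\|\chi\|_{L^2(Z)},
\]
where $Z=\{a/8\le\rho<a\}$. Then $W=\min(\rho,\rho_1)^{-\gamma}$ satisfies $\|WPF\|_{L^2}\le C\|WF\|_{L^2}$ for all $F$.
\end{prop}

\begin{proof}
Put $\chi=PF$ and $E(a)=\int_{\rho<a}|\chi|^2$, and define $E_F(a)$ in the same way from $F$. Since $\int\langle\chi-F,\chi'\rangle=0$, the Cauchy--Schwarz inequality gives
\[
E(a/8)\le C_1\big(E(a)-E(a/8)+E_F(a)\big).
\]
Hence $E(a/8)\le\theta E(a)+E_F(a)$, with $\theta=C_1/(1+C_1)<1$. Choose $\gamma$ so that $8^{2\gamma}\theta<1$.

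Let $a_j=8^{-j}\rho_1$, stopping at the first term below $Dt$, and put $\Sigma=\sum a_j^{-2\gamma}E(a_j)$. This sum is comparable to $\int_{\rho<\rho_1}W^2|\chi|^2$. Summing the last inequality gives
\[
\Sigma\le\rho_1^{-2\gamma}E(\rho_1)+8^{2\gamma}\theta\,\Sigma+C\|WF\|_{L^2}^2 .
\]
Finally $\rho_1^{-\gamma}\|\chi\|_{L^2}\le\rho_1^{-\gamma}\|F\|_{L^2}\le\|WF\|_{L^2}$. This bounds both the first term on the right and the integral of $W^2|\chi|^2$ over $\{\rho\ge\rho_1\}$.
\end{proof}

\section{Branched maximal sections and the Calabi--Yau metric on $\C^3$}

We define the data of the construction in \S4.1 and describe the model near a node in \S4.2. In \S4.3 we prove the Poincar\'e inequality which will supply the hypothesis of Proposition \ref{hole}.

\subsection{Branched maximal sections}

Let $B$ be a closed, connected, oriented 3-manifold and $L\subset B$ a link. Fix a local system of K3 lattices on $B\setminus L$, and let $H$ be the associated flat real vector bundle. Let $h$ be a section of a flat affine bundle modelled on $H$. We use only its derivative $dh$, which is a closed $H$-valued 1-form.

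Near a component of $L$ we use oriented coordinates $(s,y)\in S^1\times\C$, with $y=y_1+iy_2$ and $L=\{y=0\}$. The circle may have any length. A form is $O(|y|^m)$ if its coefficients obey this bound after applying any number of the operators $\partial_s$ and $|y|\partial_{y_i}$. The following notion is that of \cite{D1} and \cite[\S3.2]{DS}, with the behaviour along $L$ written as estimates which may be differentiated.

\begin{definition}\label{section}
We call $h$ a \emph{branched maximal section} if:
\begin{enumerate}
\item[(i)] $g_B=\frac12\,dh\cdot dh$ is positive definite on $B\setminus L$, and $d*dh=0$ for this metric;
\item[(ii)] near each component of $L$ the monodromy of a meridian is the reflection in a root $\delta$, and in suitable coordinates
\begin{equation}\label{asymp}
\begin{split}
(dh)_+&=v_1\,ds+q\,(v_2\,dy_1+v_3\,dy_2)+O(|y|),\\
dh\cdot\delta&=c_0\,d\Re\big(b\,y^{3/2}\big)+O(|y|).
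\end{split}
\end{equation}
\end{enumerate}
Here $(dh)_+$ is the component in $H_+=\delta^\perp$, and $c_0=4\sqrt2\pi/3$. The $v_i\in H_+$, $q>0$ and $b\in\C\setminus\{0\}$ are smooth functions of $s$, with $v_i\cdot v_j=2\delta_{ij}$ and $b$ defined up to sign.

We say that $h$ \emph{avoids excess roots} if no root is orthogonal to the image of $dh$ at a point of $B\setminus L$, and $\pm\delta$ are the only roots orthogonal to $v_1(s),v_2(s),v_3(s)$.
\end{definition}

Multiplying $y$ by a nonvanishing function of $s$ preserves the form of \eqref{asymp}. We use the winding number of this function to make $b$ single-valued, and its modulus to arrange that
\[
|b|=q^3 .
\]
By \eqref{asymp} we have $g_B=ds^2+q^2|dy|^2+O(|y|)$. Write $\lambda$ for the volume form of $g_B$, and $\lambda_0=q^2\,ds\we dy_1\we dy_2$.

\begin{example}\label{cy}
Let $(Y,\om,\Om)$ be a Calabi--Yau 3-fold with a Lefschetz K3 fibration over $S^2$, having one node in each singular fibre. Scale $\om$ so that the fibres have volume one. The periods of $\Om$ along the fibres define a holomorphic 1-form $[\Om]$ with values in $H\otimes\C$. Then $dh=[\om]\,ds+\Re[\Om]$ gives a branched maximal section over $S^1\times S^2$. This is the case studied in \cite{L2}.
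\end{example}

\subsection{The model on $\C^3$}

On $\C^3$ put $y=z_1^2+z_2^2+z_3^2$ and $\Om=\sqrt2\,dz_1\we dz_2\we dz_3$. For $\ep>0$ define
\[
t=\ep^{4/3},\qquad R=|z|^{1/2},\qquad r=\ep\,(|z|^2+t)^{1/4},\qquad \rho=\max(|y|,r).
\]
Then $r$ is comparable to $t+\ep R$. Since $|y|\le R^4$, we also have
\begin{equation}\label{rlower}
r\ge t\,(\rho/t)^{1/4}\ge t .
\end{equation}
The reference metric $g_\ep=ds^2+|dy|^2+\ep^4r^{-2}|dz|^2$ on $S^1\times\C^3$ has bounded geometry at scale $r$. Put $\xi=\partial_s$. We write $T=O_r(m)$ if
\[
r^k\,|\nabla^k\Lie_\xi^jT|\le C_{jk}\,m\qquad\text{for all }j,k\ge0,
\]
measured with $g_\ep$. From now on, constants are independent of $\ep$.

\begin{thm}[{Li \cite{L1}, \cite[\S2.3]{L2}}]\label{li}
There is a smooth function $U^\Li$ on $\C^3$ such that $(i\partial\bar\partial U^\Li,\ep^2\Om)$ is a Calabi--Yau structure, with metric uniformly equivalent to the restriction of $g_\ep$. For every $\eta>0$,
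\[
U^\Li=\tfrac12|y|^2+\ep^2\Big(|z|^2+\sqrt{|y|^2+r^2}\Big)^{1/2}+O_r\big(t^3\rho^{-1}(\rho/t)^\eta\big).
\]
\end{thm}

For $\ep=1$ this is Li's bound on the remainder in the double weighted spaces $C^{k,\alpha}_{-1+\eta,0}$. The general case follows by replacing $U(z)$ with $t^2U(t^{-1/2}z)$.

We compare this structure with two simpler ones. The \emph{semi-flat} potential, defined for $y\ne0$, is
\[
U^\sfl=\tfrac12|y|^2+\ep^2(|z|^2+|y|)^{1/2}.
\]
It induces the Eguchi--Hanson metric on each fibre of $y$, with the volume form required by $\ep^2\Om$; see \cite[\S2]{L1}. The \emph{flat} potential is $U^\fl=\frac12|y|^2+\ep^2|w|$ on $\C\times Q$, where $Q=\{w\in\C^3:\sum w_j^2=0\}\cong\C^2/\{\pm1\}$. The map
\begin{equation}\label{chart}
z=w+\frac{y\,\bar w}{2|w|^2}
\end{equation}
preserves $y$, and identifies $\{2|w|^2>|y|\}$ with the complement of the vanishing spheres $\{|z|^2=|y|\}$. We use it only where $|w|^2\ge|y|$. In this chart
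\begin{equation}\label{sfexp}
U^\sfl=U^\fl+\frac{\ep^2|y|}{2|w|},\qquad \Om=dy\we(\Om_0+y\,\Om_1+y^2\,\Om_2),
\end{equation}
where $\Om_j$ is a closed 2-form on $Q\setminus\{0\}$, homogeneous of degree $1-2j$. Put $\Om^\fl=dy\we\Om_0$. By Euler's formula, $\Om-\Om^\fl=d\Gamma$ for a form $\Gamma=dy\we(y\,\Gamma_1+y^2\,\Gamma_2)$, with $\Gamma_j$ homogeneous of degree $1-2j$.

Normalize $dd^c=i\partial\bar\partial$, and let $\alpha^\Li,\alpha^\sfl,\alpha^\fl$ be $d^c$ of the three potentials, each in its own complex structure. All three contain the term $\alpha_B=\frac12(y_1\,dy_2-y_2\,dy_1)$. Let $E$ be the real Euler field of $\C^3$, and put
\[
\beta^\sfl=\tfrac13\iota_E\Om,\qquad \beta^\fl=\tfrac13\iota_E\Om^\fl .
\]
These are primitives of $\Om$ and $\Om^\fl$, and $\beta^\sfl=\beta^\fl+\Gamma-\frac13d\,\iota_E\Gamma$. The integral of $\beta^\sfl$ over a vanishing sphere is $c_0y^{3/2}$.

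\begin{lem}\label{compare}
Where $R$ is bounded and $|y|\le2\ep$, we have $\alpha^\Li,\ \ep^2\beta^\sfl=O_r(\ep)$. Moreover,
\begin{align*}
\alpha^\Li-\alpha^\sfl&=O_r(r\,\ep^{1-\eta}R^{-2})&&\text{if }|y|\ge\ep,\\
\alpha^\Li-\alpha^\fl&=O_r(r\,\ep^{1-\eta}R^{-4})&&\text{if }|w|^2\ge\max(\ep,|y|).
\end{align*}
\end{lem}

\begin{proof}
Here $\rho=O(\ep)$. Both $dU^\Li$ and $E$ are $O_r(\rho)$, which gives the first claim. In the other two regions $r$ is comparable to $\ep R$.

If $|y|\ge\ep$, then $\sqrt{|y|^2+r^2}-|y|=O_r(r^2/\ep)$. Theorem \ref{li} gives $U^\Li-U^\sfl=O_r(\ep^{3-\eta})$, and one derivative costs a factor $r^{-1}$.

In the last region it gives
\[
U^\Li-U^\fl=O_r\big(\ep^2\rho R^{-2}+\ep^{4-\eta}r^{-1}\big)=O_r(r^2\ep^{1-\eta}R^{-4}).
\]
By \eqref{chart} the two complex structures differ by $O_r(\rho R^{-4})$, and they agree on $dy$. The difference of the two operators $d^c$ therefore contributes $O_r(r\rho R^{-4})$.
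\end{proof}

\subsection{A Poincar\'e inequality on annuli}

\begin{prop}\label{poincare}
There is $D$ such that the following holds on $(S^1\times\C^3,g_\ep)$ for all $a\ge Dt$. Let $Z=\{a/8\le\rho<a\}$ and $Z'=\{a/4<\rho<a/2\}$. Every smooth closed 3-form $\chi$ on $\{\rho<a\}$ has a primitive $A$ on $Z'$, in the sense of distributions, with $\|A\|_{L^2(Z')}\le Da\,\|\chi\|_{L^2(Z)}$.
\end{prop}

\begin{proof}
We use one device several times. Consider a flat bundle whose fibre $F$ is a fixed compact manifold with boundary, with isometric monodromy and a locally product metric $g_{\rm base}+l^2g_F$. Hodge theory on $F$, with absolute or relative boundary conditions, gives a homotopy operator $\mathcal K$ and a projection $\Pi$ onto harmonic forms. We apply these along the fibres. For a closed form $\chi$, vanishing near $\partial F$ in the relative case,
\[
\chi=\Pi\chi+d\mathcal K\chi,\qquad l^{-1}\|\mathcal K\chi\|_{L^2}+\|\nabla^F\mathcal K\chi\|_{L^2}\le C\|\chi\|_{L^2}.
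\]

Put $\ell=\ep a^{1/4}=a(t/a)^{3/4}$, which is much less than $a$ when $D$ is large. Put $r_0=\ep|w|^{1/2}$. On $Z\cap\{r_0\ge2\ell\}$ the metric $g_\ep$ is uniformly equivalent to the flat metric of $S^1\times\C\times Q$, in which $r_0$ is proportional to the distance from the singular set. Write $\|\chi\|$ for $\|\chi\|_{L^2(Z)}$.

First apply the device to $\{2\ell\le r_0\le3\ell\}$, fibred over the $(s,y)$-space with fibre an interval times $\R P^3$. The period of $\chi$ on $\R P^3$ is zero, because this cycle bounds in the fibre of $y$. So $\Pi\chi$ is pulled back from the base. Let $\zeta$ be a cutoff which rises from 0 to 1 across this region. Define $\chi_1$ on the flat model to be $\chi$ where $r_0\ge3\ell$, and $\Pi\chi+d(\zeta\mathcal K\chi)$ where $r_0\le3\ell$. Then $\chi_1$ is closed and $\|\chi_1\|_{L^2}\le C\|\chi\|$.

Next choose a smooth shell in $\C\times\C^2$, of fixed shape and size $a$, invariant under $\pm1$ and diffeomorphic to an interval times $S^5$. Choose it to lie strictly between the flat annuli corresponding to $Z'$ and $Z$. Apply the device to the lift of $\chi_1$, with this shell as fibre and $S^1$ as base. The shell has no cohomology in degrees 2 and 3, so $\chi_1=dA_1$ with $A_1=\mathcal K\chi_1$. Hardy's inequality on $\C^2$ gives $\|A_1/r_0\|_{L^2}\le C\|\chi\|$. Let $\zeta'$ rise from 0 to 1 across $\{3\ell\le r_0\le4\ell\}$. On $Z'$ the form
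\[
\chi_2=\chi-d(\zeta'A_1)
\]
is closed, vanishes where $r_0\ge4\ell$, and has norm at most $C\|\chi\|$.

The support of $\chi_2$ lies inside the tube $Z'\cap\{|z|^2\le2000|y|\}$. The substitution $z=y^{1/2}z'$ makes this tube a flat bundle over $S^1\times\{a/4<|y|<a/2\}$. Its fibre is a disc bundle in $T^*S^2$, its monodromy is $z'\mapsto-z'$, and $g_\ep$ is uniformly equivalent to a product metric with $l=\ell$. The relative cohomology of the fibre lies in degrees 2 and 4. So with relative boundary conditions $\Pi\chi_2=\varpi\we\tau$, where $\tau$ is the harmonic Thom form and $\varpi$ is a closed 1-form on the base.

The monodromy changes the sign of $\tau$. Hence $\varpi$ has coefficients in a flat line bundle which has no cohomology on the $y$-annulus. A last use of the device, with this annulus as fibre, gives $\varpi=df$ with $\|f\tau\|_{L^2}\le Ca\|\chi\|$. Now take $A=\zeta'A_1+\mathcal K\chi_2+f\tau$. The last two terms can be extended by zero, since their pullbacks to the boundary of the tube vanish.
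\end{proof}

\section{Collapsing $G_2$-manifolds}

Fix a branched maximal section $h$ which avoids excess roots. In \S5.1 we build a neighbourhood $N$ of the singular fibres, with explicit closed forms. In \S5.2 we complete $N$ to $M$ and solve the adiabatic equations, with estimates near $L$. The closed pair is defined in \S5.3, the main theorem is proved in \S5.4, and \S5.5 discusses the result. We write as if $L$ were connected, since its components are treated separately.

We fix $\eta\in(0,\frac14)$, to be chosen in \S5.4. We also fix a smooth $\zeta:\R\to[0,1]$ which is 0 on $(-\infty,1]$ and 1 on $[2,\infty)$.

\subsection{Construction near the singular fibres}

Theorem \ref{torelli} turns the classes $v_i(s)$ into a family $\cX\to S^1$ of hyperk\"ahler orbifolds $X_s$ of volume one. Extend their triples to 2-forms $\om_i^\orb$ on $\cX$. As the volume is constant, their volume forms extend to a closed 4-form $\mu^\orb$.

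Identify the tangent cone at the node of $X_s$ with $Q$, so that the triple becomes
\[
q^2\,dd^c|w|,\qquad q^{-1}\Re(b\,\Om_0),\qquad -q^{-1}\Im(b\,\Om_0).
\]
The possible identifications form an SO(3)-bundle over $S^1$, so we can choose them smoothly in $s$. The exponential maps then give a chart $S^1\times\{|w|<3c_1\}$ on $\cX$, in which the triple differs from this flat one by $O(|w|)$.

Take $c_2\ll c_1^2\ll1$. Use \eqref{chart} to glue $\{|y|<c_2\}\times(\cX\setminus\{|w|\le c_1\})$ to the part of $S^1\times\C^3$ over $\{|y|<c_2\}$ which is enclosed by $\{|w|=3c_1\}$. The result is a smooth 7-manifold $N$ with a map $\pi=(s,y)$. Its fibres are K3 surfaces, with one node when $y=0$. The markings of the $X_s$ identify the cohomology of the smooth fibres with the given local system. We fix the sign of the vanishing cycle $\delta$ so that $\int_\delta\beta^\sfl=c_0y^{3/2}$, with the branch used in \eqref{asymp}.

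Outside the $z$-chart we take $R$ comparable to 1 and $r$ comparable to $\ep$. We extend $g_\ep$ by $ds^2+|dy|^2+\ep^2g_{X_s}$, and $\xi$ by a lift of $\partial_s$ to $\cX$.

For a real 1-form $\alpha$ and a complex 2-form $\beta$, both independent of $s$, define the closed forms
\begin{equation}\label{model}
\begin{split}
\vi[\alpha,\beta]&=ds\we d(q^2\alpha)+\ep^2\,d\Re(b\beta),\\
\vt[\alpha,\beta]&=\tfrac12\big(d(q^2\alpha)\big)^2-\ep^2\,ds\we d\Im(b\beta).
\end{split}
\end{equation}
Write $\vi^\fl,\vt^\fl$ for the forms obtained from $\alpha^\fl,\beta^\fl$. On $\{|y|<c_2\}\times\cX$ define the closed forms
\begin{align*}
\vi^\orb&=\lambda_0+\ep^2\big(ds\we\om^\orb_1+d(qy_1\om^\orb_2+qy_2\om^\orb_3)\big),\\
\vt^\orb&=\ep^2\big(d(q^2\alpha_B\we\om^\orb_1)+q\,ds\we(dy_1\we\om^\orb_3-dy_2\we\om^\orb_2)\big)+\ep^4\mu^\orb .
\end{align*}
Let $I$ be the Poincar\'e homotopy operator which integrates along the rays of $Q$ from the vertex. The differences $\vi^\orb-\vi^\fl$ and $\vt^\orb-\vt^\fl$ pull back to zero on $\{w=0\}$, so $I$ gives primitives for them.

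Put
\begin{gather*}
\zeta_1=\zeta(|w|/c_1),\qquad \zeta_2=\zeta(|y|/\ep),\\
\si=\zeta_2|y|+2(1-\zeta_2)\ep,\qquad \zeta_3=\zeta(|w|^2/\si),
\end{gather*}
with $\zeta_1$ and $\zeta_3$ extended by zero over the vanishing spheres. Define
\begin{align*}
\alpha&=(1-\zeta_1)\big((1-\zeta_2)\alpha^\Li+\zeta_2\alpha^\sfl\big)+\zeta_1\alpha^\fl,\\
\beta&=\beta^\sfl-\zeta_1\Gamma+\tfrac13d(\zeta_1\iota_E\Gamma),
\end{align*}
and then
\begin{equation}\label{glued}
\begin{split}
\vi^0&=\vi[\alpha,\beta]+d\big(\zeta_3I(\vi^\orb-\vi^\fl)\big),\\
\vt^0&=\vt[\alpha,\beta]+d\big(\zeta_3I(\vt^\orb-\vt^\fl)\big).
\end{split}
\end{equation}
These equal $\vi^\orb$ and $\vt^\orb$ where $|w|\ge2c_1$, so they extend to smooth closed forms on $N$. Every term of $\vi^0$ contains $ds$, $dy_1$ or $dy_2$. Hence $\vi^0$ vanishes on the fibres of $\pi$.

\subsection{Construction of $M$ and the adiabatic solution}

An \emph{adiabatic triple} $T=(\Phi,\Psi,\Upsilon)$ consists of closed forms of degrees $3,4,4$, whose terms contain at least $1,2,0$ differentials from the base respectively. The \emph{level} of a term is the number of further base differentials that it contains. We associate to $T$ the forms
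\begin{equation}\label{adia}
\vi=\lambda+\ep^2\Phi,\qquad \vt=\ep^2\Psi+\ep^4\Upsilon .
\end{equation}
Where $|y|\ge2\ep$, the pair $(\vi^0,\vt^0)$ has this shape, with $\lambda_0$ in place of $\lambda$, for a triple $T^0$ which is independent of $\ep$. We regard $T^0$ as defined for all $y\ne0$. In this subsection $\si=|y|$.

The terms of level zero do not depend on a choice of coordinates. In an oriented $g_B$-orthonormal coframe $e^i$ we write them as $\sum e^i\we\om_i$, $\sum *e^i\we\om_i'$ and $\mu$, where $\om_i,\om_i',\mu$ are forms on the fibres. Put
\[
\cD(T)=\big(\om_i\we\om_j/\mu-2\delta_{ij},\ \ \om_i'-\om_i\big).
\]
Its vanishing expresses that the fibres are hyperk\"ahler and that $\Psi$ has the correct leading term.

To state uniform estimates we cover $N\setminus\{y=0\}$ by \emph{boxes}, which are charts $(x,p)\in\R^3\times\R^4$ of unit size. The $x$ are the coordinates $(s,y_1,y_2)$, recentred and divided by $\si$. Where $|w|^2\ge|y|$, the $p$ are flat coordinates on $Q$, recentred and divided by $R$, or fixed $\xi$-invariant coordinates on $\cX$. Elsewhere they are fixed coordinates in $z'=y^{-1/2}z$. Here $\si$ and $R$ are evaluated at the centre of the box. The transition maps are bounded with all derivatives.

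A tensor is $\cO(m)$ if its coefficients in boxes are $O(m)$, together with all their derivatives by $\partial_x$, $\partial_p$ and the unscaled $\partial_s$. Thus $d$ preserves this order, and $ds,dy=\cO(\si)$. We always measure a triple, or a triple of primitives, after dividing its entries by
\[
\si R^2,\qquad \si^2R^2,\qquad R^4 ,
\]
and we compute $\cD$ from the divided triple. In this sense, exchanging $g_B$ and $\lambda$ for $ds^2+q^2|dy|^2$ and $\lambda_0$ is a change of order $\cO(\si)$.

Let $T_j$ be the part of level $j$ of the divided triple, and put $\nu=\ep R/\si$. In the coordinates $(\si x,\ep Rp)$, the forms $\ep^2\Phi,\ep^2\Psi,\ep^4\Upsilon$ have coefficients $\sum\nu^jT_j$. So $\Theta(\vi)-\vt$ is a smooth function of $\lambda$ and $\sum\nu^jT_j$. Its value at $\nu=0$ vanishes when $\cD(T)=0$. Let $\cE(T)$ be its $\nu$-derivative at $\nu=0$, which is linear in $T_1$.

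Suppose that $T=\cO(1)$, that its leading 3-form is uniformly positive, and that
\[
\cD(T)=\cO(m_0),\qquad \cE(T)=\cO(m_1),\qquad T_j=\cO(m_2)\ \text{ for }j\ge1 .
\]
If $\nu$ and $m_2$ are bounded, and $m_0$ and $\nu m_2$ are small, then Taylor's theorem gives
\begin{equation}\label{taylor}
\Theta(\vi)-\vt=O_r\big(m_0+\nu m_1+\nu^2m_2\big).
\end{equation}

\begin{lem}\label{T0}
We have $T^0=\cO(1)$, with uniformly positive leading 3-form. Also $T^0_j=\cO(\si R^{-4})$ for $j\ge1$, and $\cD(T^0),\ \cE(T^0)=\cO(\si R^{-2})$.
\end{lem}

\begin{proof}
Let $T^\sfl,T^\fl,T^\orb$ be the triples of the three models. The first two are $\cO(1)$ by homogeneity. Suppose first that $q$ and $b$ are constant. The semi-flat fibres are hyperk\"ahler, since $|b|=q^3$, so $\cD(T^\sfl)=0$. The form $q^2d\alpha^\sfl$ has type $(1,1)$, and satisfies the normalization condition with $\ep^2b\,\Om$ up to a factor $1+O(\ep^2)$. So $\cE(T^\sfl)=0$ by \eqref{product}. In general, the terms involving $q'$ or $b'$ carry an extra factor $ds$ and are $\cO(\si)$. Hence $\cD$ and $\cE$ are $\cO(\si)$ for $T^\sfl$, and likewise for $T^\fl$. The terms of $T^\fl$ of positive level are also $\cO(\si)$.

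The forms of $T^\orb$ are smooth on the orbifold, so $T^\orb_j=\cO((\si/R)^j)$. By construction $\cD(T^\orb)=\cO(\si)$. Since $\si\le R^4$, we get $T^\orb-T^\fl=\cO(R^2)$, and the same bound holds after applying $I$.

Where $\zeta_3\ne1$, the quantities $R^4$ and $\si$ are comparable. There $T^0-T^\sfl=\cO(R^2)=\cO(\si R^{-2})$, which proves the claims.

Where $\zeta_3=1$, write $T^0=T^\fl+X+Y$ with $Y=T^\orb-T^\fl$. By \eqref{chart} and \eqref{sfexp}, $X=\cO(\si R^{-4})$. For $\mathcal G=\cD$ or $\cE$,
\begin{equation}\label{super}
\mathcal G(T^\fl+X+Y)=\mathcal G(T^\fl+X)+\mathcal G(T^\fl+Y)-\mathcal G(T^\fl)+\cO(|X||Y|).
\end{equation}
The first term on the right is $\cO(\si)$. Indeed $T^\fl+X=T^\sfl$ where $\zeta_1=0$, and elsewhere $X=\cO(\si)$. The other terms are $\cO(\si/R)$, $\cO(\si)$ and $\cO(\si R^{-2})$. Positivity holds because $c_1$ and $c_2/c_1^2$ are small.
\end{proof}

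The leading term of $T^0$ gives each fibre a metric, in which an Eguchi--Hanson space of size $\si^{1/4}$ is glued into $X_s$. Let $C^{k,1/2}_m$ be the usual weighted H\"older space on the fibre, whose elements are $O(R^m)$. For small $\si$, the operator
\begin{equation}\label{green}
G:C^{k,1/2}_{-2-\eta}\longrightarrow C^{k+2,1/2}_{-\eta}
\end{equation}
on functions of mean zero is uniformly bounded. We recall the standard proof. If the bound failed, Schauder estimates and rescaling would give a nonzero harmonic function of order $O(R^{-\eta})$ on the Eguchi--Hanson space, on $Q\setminus\{0\}$, or on $X_s$ with mean zero. The maximum principle excludes the first, separation of variables the second, and removal of singularities the third. The same proof applies after changing the triple by $\cO(\si R^{-2-\eta})$, since this tends uniformly to zero with $\si$.

\begin{prop}\label{adiabatic}
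After decreasing $c_2$, the map $\pi$ on $N$ extends to $\pi:M\to B$, where $M$ is a compact 7-manifold and $\pi$ is a K3 bundle over $B\setminus L$. Over $B\setminus L$ there is an adiabatic triple $T$ with $\cD(T)=\cE(T)=0$, for which the leading term of $\Phi$ represents $dh$. Near $L$,
\[
T=T^0+dS,\qquad S=\cO(\si R^{-2-\eta}),
\]
and $d(fS)$ is an adiabatic triple for every function $f$ on the base.
\end{prop}

\begin{proof}
We alter $T^0$ in four steps. Each primitive that we add has the last property in the statement.

\emph{Step 1: the periods.} The leading terms of $\Phi^0$ and $\Psi^0$ represent closed $H$-valued forms on the base. Their $H_+$-components can be computed on cycles away from the node, using the orbifold forms. Their periods on $\delta$ are
\[
c_0\,d\Re(by^{3/2})\qquad\text{and}\qquad -c_0\,ds\we d\Im(by^{3/2}).
\]
By \eqref{asymp}, these two $H$-valued forms differ from $dh$ and $*dh$ by $O(|y|)$. The differences are closed. Integrating them radially from $y=0$ gives a primitive section $k_1$ and a primitive 1-form $k_2$, with coefficients $O(|y|^2)$.

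Represent the elements of $H$, linearly, by 2-forms of order $\cO(1)$ which are closed on each fibre. For $\delta$ use a Thom form in the coordinates $z'$, odd under $z'\mapsto-z'$. For $H_+$ use forms on $\cX$ which vanish near the nodes. Then $k_1$ and $k_2$ become forms on $N\setminus\{y=0\}$, and we add their exterior derivatives to $\Phi$ and $\Psi$. The primitives are $\cO(\si R^{-2})$ after division. The leading terms now represent $dh$ and $*dh$ exactly.

\emph{Step 2: the fibres.} We perturb the triple on each fibre, in the manner of \cite{D2,F}. The integral of $\mu$ over a fibre is constant because $\Upsilon^0$ is closed. It equals 1, as we see by letting $y\to0$. For a symmetric matrix $u$ of functions of mean zero on a fibre, put
\[
a_i=d^*\sum_ku_{ik}\om_k,\qquad \mathcal N(u)_{ij}=(\om_i+da_i)\we(\om_j+da_j)/\mu-2\delta_{ij}.
\]
By Step 1, $\mathcal N(u)$ has mean zero. Regard $\mathcal N$ as a map from $C^{k+2,1/2}_{-\eta}$ to $C^{k,1/2}_{-2-\eta}$. Then $\mathcal N(0)$ has norm $O(\si)$, by Lemma \ref{T0}. The derivative at zero would be $2\Delta$ for a hyperk\"ahler triple, and here it differs from $2\Delta$ by an operator of norm $O(\si^{1/2})$. The quadratic term has norm $O(\si^{-(2+\eta)/4})$, since $R\ge\si^{1/4}$.

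As $\si^{1-(2+\eta)/4}\to0$, the bound \eqref{green} and the contraction mapping theorem give a unique small solution of $\mathcal N(u)=0$, of norm $O(\si)$. Identify nearby fibres using the flows of $\xi$ and of $\cO(1)$ lifts of the $|y|\partial_{y_i}$. The derivatives of $\mathcal N$ in these directions satisfy the same upper bounds as $\mathcal N$. Differentiating the equation therefore gives $u=\cO(\si R^{-\eta})$.

Add $-d\sum e^i\we a_i$ to $\Phi$. Here and below, forms on the fibres are extended using a horizontal distribution of order $\cO(1)$. The new $\om_i$ are a hyperk\"ahler triple. By Step 1 the forms $\om_i-\om_i'$ are exact on the fibres. Take their primitives $a_i'$ from \eqref{prim}, and add $d\sum *e^i\we a_i'$ to $\Psi$. Now $\cD(T)=0$. By \eqref{green}, the primitives used in this step are $\cO(\si R^{-2-\eta})$ after division. Hence $\cE(T)=\cO(\si R^{-2-\eta})$.

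\emph{Step 3: extension over $B$.} Theorem \ref{torelli} gives a bundle of hyperk\"ahler K3 surfaces over $B\setminus L$ with periods $dh$, and identifies it near $L$ with $N\setminus\{y=0\}$. Let $M$ be its union with $N$.

Keeping $\Phi$ and $\Psi$ unchanged near $L$, extend them over $B\setminus L$ with the leading terms given by this bundle. Say that a term has type $(i,j)$ if it has $i$ base and $j$ fibre differentials. The first term of $d\Phi$ has type $(2,2)$. It is closed on the fibres, with class $d(dh)=0$, so it can be removed by changing $\Phi$ at level one. What remains has type $(3,1)$ and is closed on the fibres. It can be removed at level two, as $b_1(K3)=0$. Similarly $d\Psi$ has type $(3,2)$ and class $d*dh=0$, and can be removed at level one. If we use \eqref{prim}, nothing changes near $L$.

For $\Upsilon$, note that the class $-p_1(M)/48$ has integral 1 on the fibres. Replacing $\alpha^\sfl$ and $\si$ in \eqref{glued} by smooth substitutes for small $|y|$, we see that $\Upsilon^0$ extends from near $\partial N$ to a closed form on all of $N$. Now $N$ retracts to $\cX$ and $b_3(X_s)=0$, so a class in $H^4(N,\R)$ is determined by its integral on a fibre. Thus $\Upsilon^0$ can be patched with a representative of $-p_1(M)/48$. Adding the exterior derivative of a fibrewise 3-form, zero near $L$, makes the leading term equal to the hyperk\"ahler volume form. We now have $\cD(T)=0$ over all of $B\setminus L$.

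\emph{Step 4: the connection.} This step follows \cite[\S2]{D1}. Write $d_f$ for the derivative along the fibres, and $I_j$ for their complex structures. The map
\[
(V_i)\longmapsto\big(\iota_{V_j}\om_k-\iota_{V_k}\om_j\big),\qquad (i,j,k)\text{ cyclic},
\]
is an isomorphism from triples of vertical vectors to triples of vertical covectors \cite[Lemma 2]{D1}. So there is a unique horizontal distribution for which $\Phi$ has no term of level one. With respect to it, $-\cE(T)$ consists of the level one terms of $\Upsilon$ and $\Psi$. Write the former as $\sum e^i\we m_i$.

Adding $d\sum f_i\,{*e^i}$ to $\Phi$ moves the distribution by vertical fields $V_i$, whose image under the above map is $\pm(d_ff_i)$. Solving with the quaternion relations, we find that $V_i$ is $\pm\frac12\nabla f_i$ plus terms $\pm\frac12I_j\nabla f_k$, and the latter are divergence-free. So $d_fm_i$ changes by $\pm\frac12(\Delta f_i)\mu$. Use $G$ to choose $f_i$ so that the new $m_i$ are closed on the fibres. Then $m_i=d_fn_i$ by \eqref{prim}, and adding $d\sum e^i\we n_i$ to $\Upsilon$ removes its level one term.

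It remains to treat $\Psi$. Take normal coordinates on $B$ at a point, and use them to index the $\om_i$. Let $\om_{ij}$ be the derivative of $\om_i$ along the horizontal lift of $\partial_j$. The equation $d\Phi=0$ gives $\om_{ij}=\om_{ji}$, and $d\Upsilon=0$ shows that the horizontal lifts preserve $\mu$. Differentiating $\om_i\we\om_k=2(g_B)_{ik}\mu$ shows that $\om_{ij}\we\om_k$ is skew in $i,k$. It is also symmetric in $i,j$, and so it vanishes. Hence $\sum\om_{ii}$ is closed and anti-self-dual. Its class is zero because $d*dh=0$, so $\sum\om_{ii}=0$. The equation $d\Psi=0$ now says that the level one term of $\Psi$ is closed on the fibres. We remove it by adding $d(f\lambda)$, with $f$ given by \eqref{prim}. Then $\cE(T)=0$.

Near $L$, the bound $\cE=\cO(\si R^{-2-\eta})$ says that the fibre forms we have removed have length $O(R^{-1-\eta})$ in the fibre metric. By \eqref{green}, $f_i$, $n_i$ and $f$ have length $O(R^{-\eta})$. Their derivatives along the base are estimated as in Step 2. After division, the three primitives are again $\cO(\si R^{-2-\eta})$.
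\end{proof}

\subsection{The closed pairs $(\vi_\ep,\vt_\ep)$}

Put $\zeta_4=\zeta(|y|/2\ep)$ and write $S=(S_\Phi,S_\Psi,S_\Upsilon)$. On $N$ define
\begin{align*}
\vi_\ep&=\vi^0+\zeta_4(\lambda-\lambda_0)+\ep^2\,d(\zeta_4S_\Phi),\\
\vt_\ep&=\vt^0+\ep^2\,d(\zeta_4S_\Psi)+\ep^4\,d(\zeta_4S_\Upsilon).
\end{align*}
Where $|y|\ge4\ep$ these are the forms \eqref{adia} of the triple $T$, and we use that formula on the rest of $M$. Both forms are smooth and closed, and $\vi_\ep$ vanishes on every fibre of $\pi$. Outside $N$ we take $r$ comparable to $\ep$, and extend $g_\ep$ by $g_B$ plus $\ep^2$ times the fibre metric.

\begin{prop}\label{torsion}
For small $\ep$ the form $\vi_\ep$ is positive, its metric is uniformly equivalent to $g_\ep$, and $\vi_\ep=O_r(1)$. The torsion of $(\vi_\ep,\vt_\ep)$ is $O_r(m)$, where
\[
m=\begin{cases}
\ep&\text{on }M_1=\{|z|^2\le\ep\},\\
\ep^{1-\eta}R^{-2}&\text{on }M_2=\{|y|\le4\ep\}\setminus M_1,\\
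\ep^2|y|^{-1}R^{-2}&\text{on }M_3=N\cap\{|y|>4\ep\},\\
\ep^2&\text{on }M\setminus N.
\end{cases}
\]
\end{prop}

\begin{proof}
Where $|y|\ge2\ep$ the number $\nu$ is bounded, and we apply \eqref{taylor} with $m_2=\si R^{-4}$. Note that $\nu m_2=\ep R^{-3}\le\ep^{1/4}$ and $\nu^2m_2=\ep^2|y|^{-1}R^{-2}$. On $M_3$ we have $m_0=m_1=0$. The same expansion gives $O_r(\ep^2)$ on $M\setminus N$. For $2\ep\le|y|\le4\ep$ we can take $m_0=m_1=\ep R^{-2-\eta}$, by Lemma \ref{T0} and Proposition \ref{adiabatic}. This gives the stated bound, as $R^4\ge\ep$.

Where $|y|\le2\ep$ the pair is $(\vi^0,\vt^0)$. Since $|b|=q^3$, the structure $(q^2d\alpha^\Li,\ep^2b\,\Om)$ is Calabi--Yau for each $s$. So the only error in the pair \eqref{model} made from $\alpha^\Li,\beta^\sfl$ comes from the terms with $q'$ and $b'$. These are $O_r(\ep)$ by Lemma \ref{compare}. This proves the bound on $M_1$, where all the cutoffs vanish.

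On the rest of $\{|y|\le2\ep\}$ we have $R^4\ge\ep$. By Lemma \ref{compare} and \eqref{sfexp}, passing to $\alpha,\beta$ changes the pair by $O_r(\ep^{1-\eta}R^{-2})$. The last terms in \eqref{glued} are $O_r(R^2+\ep)=O_r(R^2)$. Where $\zeta_3\ne1$ this is $O_r(\ep R^{-2})$, as required.

Where $\zeta_3=1$ we use \eqref{super} for the function $\Theta(\vi)-\vt$. The flat and orbifold pairs have error $O_r(\ep)$ on $\{|y|\le2\ep\}$. The two increments are $X=O_r(\ep^{1-\eta}R^{-4})$ and $Y=O_r(R^2)$, and their product is $O_r(\ep^{1-\eta}R^{-2})$. At points where $X$ is not small we may instead omit $Y$ altogether, at the cost $O_r(R^2)$, which then satisfies the same bound.

In each region $\vi_\ep$ is a small perturbation of a uniformly positive model of order $O_r(1)$. This gives the remaining claims.
\end{proof}

\subsection{The main result}

\begin{thm}\label{main}
Let $h$ be a branched maximal section over $(B,L)$ which avoids excess roots, as in Definition \ref{section}. Let $\pi:M\to B$ and the closed positive forms $\vi_\ep$, which vanish on all fibres of $\pi$, be as constructed above. There are $\kappa,K>0$ such that for all sufficiently small $\ep$ the compact manifold $M$ has a torsion-free $G_2$-structure $\tilde\vi_\ep$ with
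\[
\|\tilde\vi_\ep-\vi_\ep\|_{C^0}\le K\ep^\kappa\qquad\text{and}\qquad[\tilde\vi_\ep]=[\vi_\ep]\in H^3(M,\R).
\]
Its metric $\tilde g_\ep$ has the following properties as $\ep\to0$.
\begin{enumerate}
\item[(a)] $(M,\tilde g_\ep)$ converges to $(B,g_B)$ in the Gromov--Hausdorff sense.
\item[(b)] Near a smooth fibre, $\ep^{-2}\tilde g_\ep$ converges smoothly to the product of $\R^3$ with the K3 surface determined by $dh$. Near a node, $\ep^{-8/3}\tilde g_\ep$ converges smoothly to the product of $\R$ with a multiple of Li's metric on $\C^3$.
\item[(c)] Given a compact set $B'\subset B\setminus L$, for small $\ep$ there is an embedding of $\pi^{-1}(B')$ in $M$, close to the inclusion, which takes each fibre to a $\tilde\vi_\ep$-coassociative submanifold.
\item[(d)] The holonomy of $\tilde g_\ep$ equals $G_2$ if and only if $\pi_1(B)$ is finite.
\end{enumerate}
\end{thm}

\begin{proof}
We check the hypotheses of Theorem \ref{exist}. Multiply $\xi$ by a fixed function of $y$ which is 1 for $|y|\le c_2/2$ and 0 near $\partial N$, and extend it by zero. Since $\xi$ is bounded, the estimates for $\Lie_\xi$ are unaffected. Then (i) and (ii) follow from Proposition \ref{torsion}.

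For (iii), let $\rho=\max(|y|,r)$ on $N$ and $\rho=1$ elsewhere, and put $\rho_1=\ep^{5/4}$. Then $\{\rho<\rho_1\}\subset M_1$. Given a smooth exact $\chi$ and $a\in[Dt,\rho_1]$, take $A$ from Proposition \ref{poincare}. Define
\[
\chi'=\chi-d\big(\zeta(4\rho/a)A\big)\ \text{ on }\{\rho<a/2\},\qquad \chi'=0\ \text{ elsewhere}.
\]
This form is closed, and has compact support in the product of $S^1$ with a ball in $\C^3$. As $H^3_c(S^1\times\R^6)=0$, it lies in the closure of the exact forms. So Proposition \ref{hole} applies. Its exponent $\gamma$ depends only on the model on $M_1$, and in particular not on $\eta$. We now choose $\eta=\gamma/48$, and put
\[
W=t^{\gamma-3}\min(\rho,\rho_1)^{-\gamma}.
\]
Then (iii) holds. We have $W\le t^{-3}=\ep^{-4}$ everywhere, and $W=\ep^{-4+\gamma/12}$ outside $M_1$.

For (iv), suppose first that $x$ lies over $\{|y|\le c_2/4\}$. Near $x$ we have $r^{-3}\le W$, by \eqref{rlower}. On $\{|y|\le c_2/2\}$ the flow of $\xi$ preserves $W$ and translates $s$. By (ii) it distorts the metric by a bounded amount in bounded time. The one-dimensional Sobolev inequality along its orbits therefore gives
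\[
\sup_{s_0}\int_{\{s=s_0,\ |y|\le c_2/2\}}W^2|\chi|^2\le C\|\chi\|_W^2 .
\]
The ball $B_x$ meets only the slices with $s_0$ in an interval of length $O(r(x))$. Hence $r(x)^{-7}\int_{B_x}|\chi|^2\le C\|\chi\|_W^2$. This is the step at which the exponents become six-dimensional. For all other $x$, the scale $r$ is comparable to $\ep$, and (iv) holds because $\ep^{-7/2}\le W$.

It remains to estimate $\|\psi\|_*$. Since $R^4\ge\ep$ on $M_2$ and $R^4\ge|y|$ on $M_3$, Proposition \ref{torsion} shows that the $C^0$ and H\"older terms are $O(\ep^{1/2-\eta})$. The set $M_1$ has volume $O(\ep^7)$, so it contributes $O(\ep^{-4}\cdot\ep\cdot\ep^{7/2})=O(\ep^{1/2})$ to $\|\psi\|_W$. Outside $M_1$, the part of a fibre where $R$ lies in a given dyadic interval has volume $O(\ep^4R^4)$. Summing over these intervals gives
\[
\int_{M_2}m^2\le C\ep^{8-2\eta}|\log\ep|,\qquad \int_{M_3}m^2\le C\ep^8|\log\ep|^2,\qquad \int_{M\setminus N}m^2\le C\ep^8 .
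\]
Therefore
\[
\|\psi\|_*\le C\ep^{1/2-\eta}+C\ep^{\gamma/12-\eta}|\log\ep|\le C\ep^{\kappa},\qquad \kappa=\gamma/24 .
\]
Theorem \ref{exist} now gives $\tilde\vi_\ep=\vi_\ep+\chi$, with $\chi$ exact and $\|\chi\|_*\le K\ep^\kappa$. Interior regularity for \eqref{jeq} also gives $r^k|\nabla^k\chi|\le C_k\ep^\kappa$ for every $k$.

Part (b) follows from these bounds and the definition of $\vi_\ep$. For (a), the fibres have diameter $O(\ep)$, and outside $\{|y|\le4\ep\}$ the map $\pi$ is a Riemannian submersion up to a factor $1+o(1)$. Inside this set the slices of constant $s$ have diameter $O(\ep)$, and $|ds|=1+o(1)$.

For (c) we use McLean's deformation theory \cite{McL}. After rescaling, $\tilde\vi_\ep$ converges smoothly near each fibre $X$ to the product structure on $\R^3\times X$, uniformly over a neighbourhood of $B'$. Its restriction to any graph over $X$ is exact. In the limit, the linearized coassociative equation is $(f_i)\mapsto d\sum f_i\om_i$. This is an isomorphism from triples of functions of mean zero onto exact 3-forms, by \eqref{prim}. The implicit function theorem gives a unique small coassociative graph of mean zero over each fibre. These graphs tend to zero in $C^1$, jointly in the fibre variables and the rescaled base variables. So together they define an embedding.

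Finally, $\pi$ is proper, and each point of $B$ has arbitrarily small neighbourhoods whose preimages are connected and simply connected. Hence $\pi_1(M)\cong\pi_1(B)$, and (d) follows from \cite[Prop.~10.2.2]{J}.
\end{proof}

\subsection{Conclusions}

We compare Theorem \ref{main} with Donaldson's conjecture. By \S5.3, $\vi_\ep$ is the sum of a form pulled back from $B$ and $\ep^2$ times a closed form which depends on $\ep$ only through exact terms. So there is a fixed class $c\in H^3(M,\R)$ with
\[
\ep^{-2}[\tilde\vi_\ep]=c+\ep^{-2}\big(\mathrm{Vol}(B,g_B)+O(\ep^3)\big)\,\pi^*[B],
\]
where $[B]$ is the positive generator of $H^3(B,\mathbb Z)$. The coefficient of $\pi^*[B]$ is continuous in $\ep$. Thus $c+\tau\,\pi^*[B]$ contains a torsion-free $G_2$-structure for every sufficiently large real $\tau$, as the conjecture predicts.

Two points of the conjecture go beyond what we have proved. First, it starts from a given differentiable fibration, whereas our $M$ is built from $h$ by the Torelli theorem. We have not shown that every differentiable fibration with the same monodromy is diffeomorphic to this one. Second, near $L$ we know only that $\tilde\vi_\ep$ restricts to the fibres with size $O(\ep^\kappa)$. Making the fibres exactly coassociative there would need a version of the stability theory of \cite{E} which is uniform in $\ep$.

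The theorem takes the section $h$ as given, and we construct no sections beyond Example \ref{cy}. It reduces the construction of these $G_2$-manifolds to an equation in three dimensions: every branched maximal section over $S^3$ which avoids excess roots yields a compact, simply connected 7-manifold with a collapsing family of metrics of holonomy $G_2$.

\end{document}
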